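# Multiplicative Approximations for Euclidean Embeddings in Every Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

In $k$-Euclidean Metric Violation ($k$-EMV), also called least-squares multidimensional scaling, we are given dissimilarities $D_{ij}\ge 0$ among $n$ objects. We seek $x_1,\dots,x_n\in\mathbb R^k$ minimizing $\sum_{i,j}(D_{ij}-\|x_i-x_j\|)^2$. Anderson, Bakshi and Hopkins gave an algorithm with additive error $\varepsilon\|D\|_2^2$ and running time exponential in $\mathrm{poly}(k/\varepsilon)$. For $k>1$, we know of no published efficient algorithm with a multiplicative guarantee.

We give a deterministic $k\cdot\mathrm{polylog}(n)$-approximation that runs in polynomial time even when $k$ is part of the input. The output lies in $\mathbb R^k$, the input need not be a metric, and the ratio does not depend on the aspect ratio. With $k\cdot\mathrm{polylog}(n)/\varepsilon^2$ output dimensions, a randomized version comes within a factor $1+\varepsilon$ of the $k$-dimensional optimum.

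The algorithm fits an affine subspace to the data at every location and scale, and folds these subspaces onto one another. The main tool in its analysis is an energy inequality that charges all the local fitting errors to the optimum at once.

## 1 Introduction

A basic way to understand a dataset is to represent it by points in a low-dimensional space whose distances match the observed dissimilarities. The standard measure of fit is the sum of squared errors, which statisticians call the *raw stress* [Kru64]. Minimizing it is the main computational task of metric multidimensional scaling, and in practice it is done by local search.

Little is known about how well the stress can be minimized efficiently. The problem is NP-hard on the line [CD06], where it has an $O(\log n)$-approximation [Dha04]. It is convex when the dimension is unrestricted [BFN19]. Anderson, Bakshi and Hopkins [ABH25] pointed out that no efficient approximation algorithm was known for $k>1$, and gave an additive approximation scheme for constant $k$.

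Their scheme leaves two gaps. First, an error of $\varepsilon\|D\|_2^2$ can dwarf the optimum when the data are nearly $k$-dimensional, which is when one most wants to embed them. Second, the running time is exponential in the dimension. We address both.

### 1.1 Results

**Problem 1.1 (Euclidean Metric Violation).** Given a symmetric matrix $D\in\mathbb R_{\ge0}^{n\times n}$ with zero diagonal and an integer $k\ge1$, find $x_1,\dots,x_n\in\mathbb R^k$ minimizing
$$\mathrm{stress}_D(x)=\sum_{i,j}\big(D_{ij}-\|x_i-x_j\|\big)^2 .$$
We denote the minimum by $\mathrm{OPT}_k(D)$.

We assume that each $D_{ij}^2$ is a rational number with at most $b$ bits. Every $O(1)$ exponent below is an absolute constant.

**Theorem 1.2 (Approximation in every dimension).** There is a deterministic algorithm that, given $D$ and $k$, runs in time $\mathrm{poly}(n,b)$ and outputs $x_1,\dots,x_n\in\mathbb R^k$ with
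$$\mathrm{stress}_D(x)\le k\,(\log n)^{O(1)}\cdot \mathrm{OPT}_k(D).$$

For constant $k$, including the planar case used in visualization, the ratio is polylogarithmic. The algorithm can also trade extra dimensions for accuracy.

**Theorem 1.3 (Dimension reduction with relative error).** Suppose $D$ is a Euclidean metric of any dimension. For every integer $T\ge0$, a randomized $\mathrm{poly}(n,b)$-time algorithm outputs an embedding in $\mathbb R^{k+T}$ with expected stress at most
$$\frac{k\,(\log n)^{O(1)}}{T+1}\cdot\mathrm{OPT}_k(D).$$

A Johnson–Lindenstrauss projection to $T$ dimensions has stress $O(\|D\|_2^2/T)$ [BFN19], and this rate is optimal [BFL22]. Theorem 1.3 attains the same rate with $\|D\|_2^2$ replaced by $k\cdot\mathrm{OPT}_k(D)$, up to logarithmic factors.

**Corollary 1.4 (Bicriteria scheme).** For arbitrary $D$ and $0<\varepsilon<1$, a randomized $\mathrm{poly}(n,b,1/\varepsilon)$-time algorithm outputs an embedding in $k(\log n)^{O(1)}/\varepsilon^2$ dimensions. With probability $0.99$, its stress is at most $(1+\varepsilon)\mathrm{OPT}_k(D)$.

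We have not optimized the logarithmic factors, and for $k=1$ the ratio of [Dha04] is better. We do not obtain the PTAS in exactly $k$ dimensions that [ABH25] propose for constant $k$. We also leave open whether the factor $k$ in Theorem 1.2 is necessary.

### 1.2 Related Work

**Other fitting objectives.** Demaine et al. [DHKLU21] and Bakshi et al. [BCHJL25] give algorithms for the Kamada–Kawai objective whose guarantees involve additive error and the aspect ratio. For minimizing the *number* of incorrect distances, Bhore, Dey, de Mesmay and Newman [BDMN26] and Fan [Fan26] give approximation schemes in fixed dimension. Fan also gives a polynomial-time $O(k+k^2/\log n)$-approximation for that objective in every dimension. These results do not bound the stress, since an embedding of tiny stress can get every distance slightly wrong.

Yan and Zhao [YZ26] show that the least-squares objective for *squared* distances has no spurious local minima, given exactly realizable data and one extra dimension. The low-rank approximation results of [ABH25] have been strengthened to a PTAS in [ABH26].

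**Sources of our techniques.** Fitting affine subspaces at every location and scale goes back to Jones [Jon90], and is used for data analysis in [ACM12]. Aligning local principal components is a familiar idea in manifold learning; see [GR09]. Lemma 5.1 is a weak form of the Ramsey tree covers of [BLMN05, MN07], and Lemma 6.3 is a region-growing argument in the style of [LR99]. Lemma 3.3 is an analogue, for a different norm, of a conjecture attributed to Gower on the rank of full-dimensional scaling. Our contribution is a choice and alignment of local subspaces whose total error is bounded in terms of the optimal stress.

## 2 Technical Overview

This section is informal. Solving the problem in unrestricted dimension replaces $D$ by the distances $d_{ij}$ among points $y_1,\dots,y_n\in\mathbb R^n$, and loses only a constant factor. Write $\sigma^2=\mathrm{OPT}_k(d)$.

### 2.1 Warmup: Linear Maps Are Not Enough

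Let $v_1,v_2,v_3\in\mathbb R^2$ be unit vectors with sum zero. Consider the six points $(a,\pm\eta v_a)\in\mathbb R^3$ for $a=1,2,3$, which form a twisted ladder. Untwisting it to $(a,\pm\eta)\in\mathbb R^2$ gives stress $O(\eta^4)$.

A linear map to $\mathbb R^2$ with stress $o(\eta^2)$ would have to send each $v_a$ close to one of the two unit vectors perpendicular to the image of the axis. Three such vectors cannot sum to zero. So linear maps have unbounded approximation ratio, and we must use different projections in different places.

### 2.2 Folding Local Subspaces

Seen from $y_i$ at scale $h$, the point $y_j$ receives weight $1/(h^2+d_{ij}^2)$. Weighted principal component analysis (PCA) gives a best $k$-dimensional affine subspace for this view.

We partition the points hierarchically and give each cell a subspace fitted to roughly these weights. We then reflect each cell's subspace onto that of its parent. A point is embedded by following the reflections from its leaf to the root. Its displacement is controlled by its distances to the subspaces along the way, and we record the squares of these distances in a *mass function* $\mu$ on pairs (point, scale).

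### 2.3 Charging the Error to the Optimum

Two quantities control the error. One is the sum $\sum\mu\tau$ of the local PCA costs $\tau$, weighted by $\mu$. The other is an energy $\mathcal E(\mu)$, which measures how concentrated the mass is. Up to logarithmic factors, we prove
$$\sum\mu\tau\le\sigma\sqrt{k\,\mathcal E(\mu)}\qquad\text{and}\qquad \mathcal E(\mu)\le\sum\mu\tau .$$
Together these bound both quantities by $k\sigma^2$.

The first inequality holds for every $\mu$ (Section 4). Each view gives a linear certificate that the optimum makes errors, and an inversion identity shows that certificates from distant views are nearly orthogonal. This keeps the number of scales out of the bound.

The second inequality depends on our choice of subspaces (Section 5). We take the weights from ultrametrics, so that zooming in on a cluster can only decrease that cluster's residual.

## 3 Preliminaries

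We assume $k\le n-2$, since otherwise the dimension constraint is vacuous. Let $L=\lceil\log_2n\rceil$, and write $\alpha\lesssim\alpha'$ if $\alpha\le L^{O(1)}\alpha'$. The notation $O(\cdot)$ hides only absolute constants. Sums over pairs are over ordered pairs, and the norm of a linear map is its operator norm.

Until Section 6.3, we fix distinct points $y_1,\dots,y_n\in\mathbb R^n$, and set $d_{ij}=\|y_i-y_j\|$ and $\sigma^2=\mathrm{OPT}_k(d)$. We rescale so that $\min_{i\ne j}d_{ij}=n$. The *scales* are $h_\ell=2^\ell$ for *levels* $0\le\ell\le J$, where $J$ is the least integer with $h_J\ge\max d_{ij}$.

**Flats.** A *flat* is a $k$-dimensional affine subspace $A\subseteq\mathbb R^n$. Its residual map is $r_A(y)=y-\mathrm{proj}_A(y)$. For weights $w\in\mathbb R^n_{\ge0}$, let
$$\tau(w)=\min_A\sum_j w_j\|r_A(y_j)\|^2 .$$
The minimum is attained by a *PCA flat*, which passes through the weighted mean and is spanned by $k$ top eigenvectors of the weighted covariance.

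**Fact 3.1 (Orthogonality of residuals).** Let $A$ be a PCA flat for $w$. Let $M$ be a linear map and $g$ an affine map, both from $\mathbb R^n$ to the same Euclidean space. Then
$$\sum_jw_j\langle Mr_A(y_j),g(y_j)\rangle\le\tau(w)\,\|M\|\,\mathrm{Lip}(g).$$

*Proof.* Write $g(y)=g(\mathrm{proj}_Ay)+\nabla g\cdot r_A(y)$. Under $w$, the residuals have mean zero and are uncorrelated with the projections. So only the second term contributes. ∎

The next fact uses the classical decomposition into principal angles; see [DK70].

**Fact 3.2 (Folds).** For any flats $A,A'$, one can compute an isometry $F$ of $\mathbb R^n$ with $F^2=\mathrm{id}$ and $F(A)=A'$ such that
$$y-F(y)=Mr_A(y)+M'r_{A'}(y)\quad\text{for all }y,$$
where $M,M'$ are linear maps of norm at most $\sqrt2$.

*Proof.* Put the origin at the midpoint of a closest pair of points of $A$ and $A'$. Then $A=o+E$ and $A'=-o+E'$, where $E,E'$ are linear subspaces and $o\perp E+E'$. Choose orthonormal bases $(e_a)$ and $(e'_a)$ of $E$ and $E'$ so that the spaces $\mathrm{span}(e_a,e'_a)$ are mutually orthogonal, and $e_a,e_a'$ make an angle $\theta_a\in[0,\pi/2]$. We define $F$ on each orthogonal summand.

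On $(E+E')^\perp$, let $F=-\mathrm{id}$. In this component, $y-F(y)=r_A(y)+r_{A'}(y)$. If $\theta_a=0$, let $F$ fix $e_a$.

On each remaining plane, let $F$ be the reflection exchanging $e_a$ and $e'_a$, and let $\nu$ be the unit normal to its mirror. Suitable unit normals $\nu_1,\nu_2$ to $e_a,e'_a$ in this plane satisfy $\nu_1+\nu_2=2\cos(\theta_a/2)\nu$. The component of $y-F(y)$ in the plane is therefore
$$2\langle y,\nu\rangle\nu=\frac{\langle r_A(y),\nu_1\rangle+\langle r_{A'}(y),\nu_2\rangle}{\cos(\theta_a/2)}\,\nu .\qquad∎$$

**Restoring Euclidean distances.** For a symmetric matrix $\delta$ with zero diagonal, put $\|\delta\|_*^2=\sum_{i\ne j}\delta_{ij}^2/d_{ij}^2$. The squared Euclidean distance matrices form a closed convex cone, which contains $d^2=(d_{ij}^2)$.

**Lemma 3.3 (Projection does not add dimensions).** Let $\delta'$ be symmetric with zero diagonal. Suppose that $v^\top\delta'v=0$ for all $v$ in a subspace of $\mathbf 1^\perp$ of codimension at most $m$. Let $\delta_{ij}=\|x_i-x_j\|^2$ be the $\|\cdot\|_*$-projection of $\delta'$ onto the cone. Then the points $x_i$ have affine dimension at most $m$, and
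$$\mathrm{stress}_d(x)\le\|\delta'-d^2\|_*^2 .$$

*Proof.* We have $|d_{ij}-\sqrt{\delta_{ij}}|\le|d_{ij}^2-\delta_{ij}|/d_{ij}$, and projection onto a convex set is nonexpansive. This gives the stress bound.

Let $U$ be the matrix with off-diagonal entries $(\delta'_{ij}-\delta_{ij})/d_{ij}^2$ and zero row sums. Optimality of the projection gives
$$-2f^\top Uf=\sum_{i,j}U_{ij}(f_i-f_j)^2\le0\quad\text{for all }f\in\mathbb R^n,$$
and also $\sum_{i,j} U_{ij}\delta_{ij}=0$. Hence $U\succeq0$, and $U$ annihilates every coordinate vector of the configuration $x$.

Center the configuration, and let $v\neq0$ lie in the span of its coordinate vectors. Then $v\perp\mathbf 1$, $Uv=0$ and $\sum_iv_ix_i\ne0$. Expanding $d_{ij}^2$ gives
$$v^\top\delta'v=v^\top\delta v+\sum_{i,j}U_{ij}v_iv_jd_{ij}^2=-2\Big\|\sum_iv_ix_i\Big\|^2-2\sum_{i,j}U_{ij}\langle v_iy_i,v_jy_j\rangle<0 .$$
So this span meets the given subspace only in $0$, and has dimension at most $m$. ∎

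**Remark 3.4 (Precision).** The centered Gram matrix determined by $(D_{ij}^2)$ is rational. If it is positive semidefinite of rank at most $k$, factoring it gives an exact embedding. Otherwise it has a negative eigenvalue or $k+1$ nonzero eigenvalues. These have magnitude at least $2^{-\mathrm{poly}(n,b)}$, so $\mathrm{OPT}_k(D)\ge2^{-\mathrm{poly}(n,b)}$.

As is customary, we treat eigendecompositions and convex programs as exact. Computing them to polynomially many bits adds exponentially small errors to our inequalities, and the lower bound on the optimum absorbs these. The Gram matrix in Lemma 3.3 is then truncated to its top $m$ eigenvalues.

## 4 An Energy Lower Bound

A *node* is a pair $s=(i,\ell)$ of a point and a level. Set
$$w_s(j)=\frac1{h_\ell^2+d_{ij}^2},\qquad\tau_s=\tau(w_s).$$
A *mass function* $\mu$ assigns a nonnegative number to each node. Its *energy* is
$$\mathcal E(\mu)=\sum_{(i,\ell),(j,p)}\frac{\mu(i,\ell)\,\mu(j,p)}{h_\ell^2+h_p^2+d_{ij}^2}.$$
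The kernel equals $\int_0^\infty e^{-\lambda h_\ell^2}e^{-\lambda h_p^2}e^{-\lambda d_{ij}^2}\,d\lambda$, so it is positive semidefinite. Hence $\sqrt{\mathcal E}$ satisfies the triangle inequality.

**Theorem 4.1 (Energy inequality).** Every mass function satisfies
$$\sum_s\mu(s)\tau_s\lesssim\sigma\sqrt{k\,\mathcal E(\mu)}.$$

Fix an optimal embedding $z_1,\dots,z_n\in\mathbb R^k$ of $d$. Write
$$d^*_{jl}=\|z_j-z_l\|,\qquad e_{jl}=|d_{jl}-d^*_{jl}|,\qquad\Delta_{jl}=d_{jl}^2-(d^*_{jl})^2 .$$
Thus $\sum_{j,l} e_{jl}^2=\sigma^2$.

### 4.1 Certificates from Regression

Let $V\subseteq\mathbb R^n$ consist of the vectors $(g(z_j))_j$, where $g$ is a real affine function. Then $\dim V\le k+1$. For weights $w$, define a symmetric matrix $S_w$ by
$$f^\top S_wf=\min_{g\in V}\sum_jw_j(f_j-g_j)^2. \tag{1}$$
Explicitly, $S_w=W^{1/2}(I-P)W^{1/2}$, where $W=\mathrm{diag}(w)$ and $P$ is the orthogonal projection onto $W^{1/2}V$. In particular, $S_wV=0$.

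**Lemma 4.2 (One certificate).** For all weights $w$,
$$\tau(w)\le-\frac12\sum_{j,l}S_w(j,l)\Delta_{jl},\qquad\quad\tau(w)^2\le k\sum_{j,l}w_jw_l\Delta_{jl}^2 .$$

*Proof.* Sum (1) over the coordinates of $y$. This shows that $\sum_{j,l} S_w(j,l)\langle y_j,y_l\rangle$ is the minimum of $\sum_jw_j\|y_j-g(z_j)\|^2$ over affine maps $g:\mathbb R^k\to\mathbb R^n$. That minimum is at least $\tau(w)$. Since $S_wV=0$, it also equals $-\frac12\sum S_w(j,l)\Delta_{jl}$.

As $\Delta_{jj}=0$, the last expression equals $\frac12\sum P_{jl}\sqrt{w_jw_l}\,\Delta_{jl}$. The second bound follows from Cauchy–Schwarz and $\|P\|_F^2\le k+1$. ∎

To combine certificates, we use the concatenated points $\tilde y_j=(y_j,z_j)$, with distances $\tilde d_{jl}$. For $s=(i,\ell)$, let $\tilde w_s(j)=1/(h_\ell^2+\tilde d_{ij}^2)$ and $S_s=S_{\tilde w_s}$.

**Lemma 4.3 (Certificates are nearly orthogonal).** For nodes $s=(i,\ell)$ and $t=(i',p)$,
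$$\sum_{j,l}S_s(j,l)S_t(j,l)\,\tilde d_{jl}^2\le\frac{2(k+1)}{h_\ell^2+h_p^2+d_{ii'}^2}.$$

*Proof.* Write $w=\tilde w_s$. Take a basis of $V$ that is orthonormal for the weights $w$, and let $\kappa_j$ be the vector of its values at $j$. Then $\sum_jw_j\|\kappa_j\|^2\le k+1$, and $S_s(j,l)=-w_jw_l\langle\kappa_j,\kappa_l\rangle$ for $j\ne l$.

Let $v_j=(\tilde y_j-\tilde y_i,\,h_\ell)$, so that $\|v_j\|^2=1/w_j$. Let $\phi_j=v_j/\|v_j\|^2$ be its inversion. For all $j,l$,
$$S_s(j,l)\,\tilde d_{jl}^2=-\langle\kappa_j,\kappa_l\rangle\big(w_j+w_l-2\langle\phi_j,\phi_l\rangle\big).$$
Multiply by $S_t(j,l)$ and sum. The terms containing $w_j$ or $w_l$ vanish because $S_tV=0$.

For any fixed vector $\phi$, the coordinates of $j\mapsto\kappa_j\otimes\phi$ lie in $V$. By (1), the remaining sum satisfies
$$2\sum_{j,l}S_t(j,l)\langle\kappa_j\otimes\phi_j,\kappa_l\otimes\phi_l\rangle\le2\sum_j\tilde w_t(j)\|\kappa_j\|^2\|\phi_j-\phi\|^2 .$$
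Choose $\phi=v/\|v\|^2$, where $v=(\tilde y_{i'}-\tilde y_i,\,h_\ell+h_p)$. The distance formula for inversion gives
$$\|\phi_j-\phi\|^2=\frac{\|v_j-v\|^2}{\|v_j\|^2\|v\|^2}=\frac{w_j}{\tilde w_t(j)\,\|v\|^2}.$$
The sum is therefore at most $2(k+1)/\|v\|^2$. Finally, $\|v\|^2\ge h_\ell^2+h_p^2+d_{ii'}^2$. ∎

### 4.2 Small Scales

At scales below $\sigma$, the optimum may stretch some distances greatly, so $\tilde w_s$ need not resemble $w_s$. We use a separate bound there.

**Lemma 4.4 (Robust local bound).** For every node $s$,
$$\tau_s^2\le O(k)\sum_{j,l}w_s(j)\,e_{jl}^2 .$$

*Proof.* Write $w=w_s$ and $\rho_j=w_j^{-1/2}$, so that $d_{jl}\le\rho_j+\rho_l$. Put
$$\Xi=\sum_{j,l}w_jw_l(\rho_j+\rho_l)^2e_{jl}^2\le4\sum_{j,l}w_je_{jl}^2 .$$
Call a pair *wild* if $d^*_{jl}>8(\rho_j+\rho_l)$. Every other pair satisfies $|\Delta_{jl}|\le9(\rho_j+\rho_l)e_{jl}$.

We will move weight until no wild pair remains in the support. Moving weight $\omega$ from $j$ to $l$ *costs* $\omega d_{jl}^2$. If one round of moves turns $w$ into $w'$, then $\tau(w)\le2\tau(w')+2\cdot\mathrm{cost}$.

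*Few points cover the wild pairs.* Let $\Omega$ be the vertex set of a maximal matching of wild pairs. Take two matched pairs $\{j,l\}$ and $\{j',l'\}$ with $\rho_j+\rho_l\ge\rho_{j'}+\rho_{l'}$. By the triangle inequality, one of $j,l$, say $j$, satisfies
$$d^*_{jj'}>4(\rho_j+\rho_l)\ge2(\rho_j+\rho_{j'}).$$
Then $e_{jj'}\ge\rho_j+\rho_{j'}$, so $(j,j')$ contributes at least $1$ to $\Xi$. So does each matched pair. These contributions are distinct, and hence $|\Omega|=O(\sqrt\Xi)$. If $\Omega$ is empty, Lemma 4.2 finishes the proof.

*First round.* Let $\omega=w(\Omega)$. Sample $a\in\Omega$ with probability $w_a/\omega$. By Markov's inequality, some $a$ satisfies
$$\omega\rho_a^2\le3|\Omega|,\qquad\omega\sum_lw_l(\rho_a+\rho_l)^2e_{al}^2\le3\Xi. \tag{2}$$
Move all the weight of $\Omega$ to $a$. This costs at most $8|\Omega|$.

*Second round.* Let $N$ be the set of $l\notin\Omega$ for which $\{a,l\}$ is wild. These points satisfy $e_{al}\ge d_{al}$. By Cauchy–Schwarz and (2),
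$$\sum_{l\in N}w_ld_{al}^2\le\sqrt{3\Xi\,w(N)/\omega}.$$
If $w(N)\le\omega$, move the weight of $N$ to $a$. Otherwise, spread the weight of $a$ over $N$ in proportion to $w$. Either choice costs at most $\sqrt{3\Xi}$.

The final weights $w'$ have no wild pair in their support. They are at most $2w$ outside $\Omega$, at most $2\omega$ at $a$, and zero on the rest of $\Omega$. Together with (2), this gives $\sum w'_jw'_l\Delta_{jl}^2=O(\Xi)$. Lemma 4.2 yields $\tau(w')=O(\sqrt{k\Xi})$, and therefore $\tau(w)=O(\sqrt{k\Xi})$. ∎

*Proof of Theorem 4.1.* We split the sum into three ranges of scales.

*Scales $h_\ell\ge\sigma$.* Here $d^*_{ij}\le d_{ij}+h_\ell$, so $w_s\le3\tilde w_s$. Let $S=\sum\mu(s)S_s$, summed over the nodes in this range. We have $|\Delta_{jl}|\le\sqrt2\,e_{jl}\tilde d_{jl}$. By Lemma 4.2, Cauchy–Schwarz and Lemma 4.3, the range contributes at most
$$\frac32\sum_{j,l}|S_{jl}\Delta_{jl}|\le\frac{3\sigma}{\sqrt2}\Big(\sum_{j,l}S_{jl}^2\,\tilde d_{jl}^2\Big)^{1/2}\le3\sigma\sqrt{(k+1)\mathcal E(\mu)}.$$

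*Scales $\sigma/n^2\le h_\ell<\sigma$.* There are $O(L)$ such levels. Fix one, and write $h=h_\ell$ and $\mu_i=\mu(i,\ell)$. Omit indices with $\mu_i=0$. Put $U_i=\sum_{i'}\mu_{i'}/(2h^2+d_{ii'}^2)$, so that $\sum_i\mu_iU_i\le\mathcal E(\mu)$. Cauchy–Schwarz and Lemma 4.4 give
$$\Big(\sum_i\mu_i\tau_{i,\ell}\Big)^2\le O(k)\,\mathcal E(\mu)\sum_{j,l}e_{jl}^2\sum_i\frac{\mu_i}{U_i(h^2+d_{ij}^2)}.$$
It suffices to show that the innermost sum is $O(L)$.

Group the indices $i$ by $R\le(h^2+d_{ij}^2)^{1/2}<2R$, for $R=h,2h,4h,\dots$. In a group of total mass $m$, we have $U_i\ge m/(18R^2)$, so the group contributes at most $18$. Since $U_i\ge\mu_i/(2h^2)$, the groups with $R\ge nh$ together contribute at most $2/n$.

*Scales $h_\ell<\sigma/n^2$.* Any flat through $y_i$ shows that $\tau_{i,\ell}\le n$. The diagonal terms of the energy give $\sum_i\mu(i,\ell)\le h_\ell\sqrt{2n\mathcal E(\mu)}$. Summing a geometric series, this range contributes $O(\sigma\sqrt{\mathcal E(\mu)})$. ∎

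## 5 Fitting Flats at Every Scale

We now compute flats whose residuals have low energy. Their weights come from a small family of ultrametrics.

**Lemma 5.1 (Ultrametric cover).** One can compute at most $L+1$ ultrametrics $u_t$ on $[n]$ with the following properties, where $\Lambda=36L^2$.

1. Their nonzero values are integer powers of two and are at most $h_J$.
2. For all $t,i,j$, we have $d_{ij}\le\Lambda u_t(i,j)$.
3. Every $i$ has a *home* index $t$ such that $u_t(i,j)\le d_{ij}$ for all $j$.

*Proof.* Mark the points that have no home yet, and put $K=3L^2$. We build one ultrametric by splitting $[n]$ recursively.

Consider a set $U$ of diameter $R>0$. One endpoint $v$ of a diameter has at most half of the marked points of $U$ within distance $R/3$. Let $U_a$ be the points of $U$ within distance $aR/(3K)$ of $v$. Since $(1+1/(2L))^{K-1}>n$, there is $0\le a<K$ such that $U_{a+1}$ has at most $1+1/(2L)$ times as many marked points as $U_a$.

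Unmark $U_{a+1}\setminus U_a$, and split $U$ at distance $(a+\frac12)R/(3K)$ from $v$. Between the two parts, let $u_t$ be the largest power of two not exceeding $R/(6K)$. Then recurse on both parts.

This defines an ultrametric satisfying properties 1 and 2. A point that stays marked is always at distance at least $R/(6K)$ from the other part, so it satisfies property 3.

Charge the lost marks equally to the marked points of $U_a$. Each charge is at most $1/(2L)$. Whenever a point is charged, the number of marks in its part at least halves, so it is charged at most $L$ times. Thus at least half of the marks survive, and $L+1$ rounds suffice. ∎

A *$(t,\ell)$-ball* is an equivalence class of the relation $u_t(i,j)\le h_\ell$, regarded as carrying its labels $t$ and $\ell$. It is *active* if it contains a point with home $t$. For a $(t,\ell)$-ball $B$ and any $i\in B$, define
$$w_B(j)=\frac1{\max(h_\ell,u_t(i,j))^2}.$$
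This does not depend on the choice of $i$. Let $A_B$ be a PCA flat for $w_B$. Property 2 gives
$$\tau(w_B)\lesssim\tau_{i,\ell}\qquad\text{for all }i\in B. \tag{3}$$

Let $a_t(i,\ell)=\|r_{A_B}(y_i)\|^2$ if the $(t,\ell)$-ball $B$ containing $i$ is active, and let $a_t(i,\ell)=0$ otherwise. Define
$$\mu_t(i,\ell)=\sum_{p\le\ell}(\ell-p+1)^6a_t(i,p),\qquad a=\sum_ta_t,\qquad\mu=\sum_t\mu_t. \tag{4}$$
From now on, $\mu$ denotes this mass function.

**Lemma 5.2 (Residuals have low energy).** We have $\mathcal E(\mu)\lesssim k\sigma^2$ and $\sum_s\mu(s)\tau_s\lesssim k\sigma^2$.

*Proof.* Fix $t$. For a $(t,q)$-ball $B$ and $p\le q$, put $m_p(B)=\sum_{i\in B}a_t(i,p)$. Let
$$Z_q=\sum_{B\text{ at level }q}\frac{m_q(B)^2}{h_q^2},\qquad Z=\sum_qZ_q .$$
Since $m_q(B)\le h_q^2\,\tau(w_B)$, inequality (3) gives
$$Z\lesssim\sum_s\mu_t(s)\tau_s. \tag{5}$$

*Zooming in decreases residuals.* Let $B$ be a ball at level $p<J$, with parent $B'$ at level $p+1$. Then $w_B=w_{B'}+\frac34h_p^{-2}\mathbf 1_B$. The flat $A_B$ is optimal for $w_B$, and $A_{B'}$ is optimal for $w_{B'}$. Adding the two optimality inequalities gives
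$$\sum_{i\in B}\|r_{A_B}(y_i)\|^2\le\sum_{i\in B}\|r_{A_{B'}}(y_i)\|^2 .$$
Parents of active balls are active. Hence $m_p(B)\le m_q(B)$ for every ball $B$ at level $q\ge p$. Applying Cauchy–Schwarz over the level-$p$ balls inside $B$ gives a second bound, and together they yield
$$\sum_{B\text{ at level }q}\frac{m_p(B)^2}{h_q^2}\le\min\big(Z_q,\ n4^{p-q}Z_p\big). \tag{6}$$

*Bounding the energy.* Let $(i,\ell)$ and $(j,p)$ lie in the support of $\mu_t$. Their balls are active, so they contain points $i'$ and $j'$ with home $t$. Let $q\ge\max(\ell,p)$ be least such that $i$ and $j$ share a $(t,q)$-ball. Then
$$h_q\le\max(h_\ell,h_p,u_t(i',j'))\le d_{ij}+\Lambda(h_\ell+h_p).$$
Grouping pairs of nodes by this common ball, we obtain
$$\begin{aligned}\mathcal E(\mu_t)&\lesssim\sum_q\ \sum_{B\text{ at level }q}\frac1{h_q^2}\Big(\sum_{p\le q}(q-p+1)^7m_p(B)\Big)^2\\&\lesssim\sum_{p\le q}(q-p+1)^{16}\min\big(Z_q,\ n4^{p-q}Z_p\big)\ \lesssim\ Z .\end{aligned}$$
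The second step uses Cauchy–Schwarz and (6). The last step uses the first term of the minimum when $q-p\le L$, and the second term otherwise.

By (5) and Theorem 4.1, $\mathcal E(\mu_t)\lesssim\sigma\sqrt{k\mathcal E(\mu_t)}$. Hence $\mathcal E(\mu_t)\lesssim k\sigma^2$. The triangle inequality gives the same bound for $\mu$, and Theorem 4.1 then bounds $\sum_s\mu(s)\tau_s$. ∎

## 6 Euclidean Metric Violation: Algorithm and Analysis

**Theorem 6.1 (Rounding Euclidean inputs).** For $0\le T\le n$, Algorithm 6.2 runs in time $\mathrm{poly}(n,J)$ and outputs an embedding in $\mathbb R^{k+T}$ with
$$\mathbb E\,\mathrm{stress}_d(x)\lesssim\frac{k\sigma^2}{T+1}.$$
It is deterministic when $T=0$.

> **Algorithm 6.2 (Folding for $k$-EMV).**
>
> **Input:** Distinct points $y_1,\dots,y_n$, and integers $k\ge1$ and $T\ge0$.
>
> **Operations:**
> 1. Compute the flats $A_B$ and the mass function $\mu$ of Section 5.
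> 2. Compute the nested partitions of Lemma 6.3.
> 3. Fold each cell's flat onto its parent's flat, and compute the errors $E_{ij}$ in (8).
> 4. Form the matrix $\delta'$ in (13), and project it as in Lemma 3.3.
>
> **Output:** Points realizing the projected matrix.

### 6.1 Choosing Where to Cut

Nearby points in different cells are folded differently. We therefore place the cuts away from concentrations of mass.

**Lemma 6.3 (Cheap partitions).** One can compute nested partitions $\mathcal P_0,\dots,\mathcal P_J=\{[n]\}$ whose level-$\ell$ cells have diameter at most $h_\ell$, such that
$$\sum_{i\ne j}\frac{\mu(i,q_{ij})\,\mu(j,q_{ij})}{d_{ij}^2}\lesssim\mathcal E(\mu).$$
Here $q_{ij}$ is the least level at which $i$ and $j$ share a cell.

*Proof.* Work from the top down. Consider $C\in\mathcal P_q$ with $q\ge1$, and write $h=h_q$ and $\mu_i=\mu(i,q)$. We split $C$ by repeatedly removing a ball of radius at most $h/4$. Separating $i$ from $j$ costs $\mu_i\mu_j/d_{ij}^2$.

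Let $U\subseteq C$ be the remaining set, and let $v$ be its point of largest mass. If $\mu_v=0$, split $U$ into singletons. Otherwise put $t_i=d_{vi}$ and $U_r=\{i\in U:t_i<r\}$. When $t_i<r<t_j$, we have $d_{ij}^2\ge(r-t_i)(t_j-r)$. So, for $r$ different from every $t_i$, removing $U_r$ costs at most $I(r)I'(r)$, where
$$I(r)=\sum_{i\in U_r}\frac{\mu_i}{r-t_i},\qquad I'(r)=\sum_{j\in U\setminus U_r}\frac{\mu_j}{t_j-r}.$$

Choose $r$ uniformly among the radii in $(0,h/4]$ that are at least $h/(16n)$ from every $t_i$. These radii have measure at least $h/8$, so $\mathbb E\,|r-t_i|^{-1}=O(L/h)$. Therefore $\mathbb E\,I'(r)=O(L)\,\mu(C)/h$, and
$$\mathbb E\,\frac{I(r)}{\mu(U_r)}\le\frac{O(L)}h\sum_{i\in U}\frac{\mu_i}{\mu(\{j\in U:t_j\le t_i\})}\le\frac{O(L)}h\Big(1+\ln\frac{\mu(U)}{\mu_v}\Big)=\frac{O(L^2)}h .$$
By Markov's inequality, some radius has cost $O(L^3)\mu(U_r)\mu(C)/h^2$. We find one by minimizing cost divided by $\mu(U_r)$ over the at most $n$ distinct balls.

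The removed balls are disjoint, so splitting $C$ costs $O(L^3)\mu(C)^2/h^2$ in total. Finally,
$$\frac{\mu(C)^2}{h^2}\le3\sum_{i,j\in C}\frac{\mu_i\mu_j}{2h^2+d_{ij}^2},$$
and the right-hand sides sum to at most $3\mathcal E(\mu)$ over all cells and levels. ∎

### 6.2 Bounding the Folding Error

**The folds.** Cells carry their levels, and the cells at level $0$ are singletons. For each $C\in\mathcal P_\ell$, pick a representative $i_C\in C$ and let $t(C)$ be its home. Let $B(C)$ be the $(t(C),\ell)$-ball containing $i_C$. This ball is active, and it contains $C$ by property 3 of Lemma 5.1. Put $A_C=A_{B(C)}$. Then
$$\|r_{A_C}(y_j)\|^2\le a(j,\ell)\qquad\text{for all }j\in B(C). \tag{7}$$

For a cell $C$ with parent $C'$, let $F_C$ be the fold exchanging $A_C$ and $A_{C'}$. Set $\Phi_{\rm root}=\mathrm{id}$ and $\Phi_C=\Phi_{C'}\circ F_C$. Then $\Phi_C$ maps $A_C$ onto $A_{\rm root}$.

Define the folded point $\hat x_j\in A_{\rm root}$ by $\hat x_j=\Phi_C(\mathrm{proj}_{A_C}y_j)$, where $C$ is the level-$0$ cell of $j$. For every cell $C$ and every $j\in[n]$, let
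$$\xi_C(j)=y_j-\Phi_C^{-1}(\hat x_j).$$
This is the displacement of $j$ when the folded configuration is placed in $A_C$. For a cell $C$ with parent $C'$, also put
$$\bar\xi_C=\tfrac12(\xi_C+\xi_{C'}),\qquad\psi_C=\xi_{C'}-\xi_C .$$
Note that $\psi_C(j)$ is an affine function of $\hat x_j$.

**The error terms.** Let $\beta$ be a symmetric bilinear map from $\mathbb R^n\times\mathbb R^n$ to a Euclidean space, with $\|\beta(u,v)\|\le\|u\|\|v\|$. For Theorem 1.2, it is the inner product. Define
$$E_{ij}=\beta\big(\xi_{\rm root}(i),\xi_{\rm root}(j)\big)-\sum_{C\ni i}\beta\big(\bar\xi_C(i),\psi_C(j)\big)-\sum_{C\ni j}\beta\big(\bar\xi_C(j),\psi_C(i)\big), \tag{8}$$
where the sums omit the root.

If $\sum_jv_j=0$ and $\sum_jv_j\hat x_j=0$, then $v$ annihilates all affine functions of $\hat x$. For such $v$,
$$\sum_{i,j}v_iv_jE_{ij}=\beta(y_v,y_v),\qquad\text{where }y_v=\sum_jv_jy_j. \tag{9}$$

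**Lemma 6.4 (Folding error).** We have
$$\sum_{i\ne j}\frac{\|E_{ij}\|^2+\|E_{ii}\|^2}{d_{ij}^2}\lesssim k\sigma^2 .$$

*Proof.* We split $E_{ij}$ into a near part, controlled by Lemma 6.3, and a far part, controlled by orthogonality of residuals.

*Step 1: telescoping.* Fix $i$, and let $C_0\subseteq\dots\subseteq C_J$ be its cells. We abbreviate the objects attached to $C_p$ as $F_p,r_p,\xi_p,\bar\xi_p$.

If a non-root cell $C$ contains both $i$ and $j$, its two summands in (8) add up to
$$\beta(\xi_{C'}(i),\xi_{C'}(j))-\beta(\xi_C(i),\xi_C(j)).$$
These differences telescope. With $q=q_{ij}$, we obtain
$$E_{ij}=\beta(\xi_q(i),\xi_q(j))-g_{i,q}\big(y_j-\xi_q(j)\big)-g_{j,q}\big(y_i-\xi_q(i)\big). \tag{10}$$
Here $g_{i,q}$ is the affine map
$$g_{i,q}(y)=\sum_{p<q}\beta\big(\bar\xi_p(i),\ F_p\cdots F_{q-1}y-F_{p+1}\cdots F_{q-1}y\big),$$
and $g_{j,q}$ is defined in the same way from the cells of $j$.

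In particular, $\|E_{ii}\|\le\|\xi_0(i)\|^2\le\mu(i,0)$. Since $d_{ij}\ge n$, the terms $\|E_{ii}\|^2$ contribute at most $\sum_i\mu(i,0)^2\le2\mathcal E(\mu)$ to the sum in the lemma.

*Step 2: expansion in residuals.* Each fold is an isometric involution, so
$$\|\xi_{p+1}(i)\|\le\|\xi_p(i)\|+\|y_i-F_py_i\|.$$
By Fact 3.2 and (7), it follows that $\|\xi_\ell(i)\|\le O(1)\sum_{p\le\ell}\sqrt{a(i,p)}$. Put $c_q=\sum_{\ell\le q}\|\xi_\ell(i)\|$. By Cauchy–Schwarz and (4), for every level $q$,
$$\sum_{p\le q}c_p\le O(1)\sum_{p\le q}(q-p+1)^2\sqrt{a(i,p)}=O\big(\sqrt{\mu(i,q)}\big). \tag{11}$$

The definition of $g_{i,q}$ gives $\mathrm{Lip}(g_{i,q})\le2c_q$ and
$$g_{i,q+1}(y)=g_{i,q}(F_qy)+\beta(\bar\xi_q(i),F_qy-y).$$
So $g_{i,q+1}(y)-g_{i,q}(y)$ is a linear map of norm $O(c_{q+1})$ applied to $F_qy-y$. By Fact 3.2, we can therefore write
$$g_{i,q}(y)=\sum_{p<q}M_pr_p(y)+M'_qr_q(y),\qquad\|M_p\|=O(c_{p+1}),\quad\|M'_q\|=O(c_q).$$
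The linear maps $M_p$ depend on $i$ but not on $q$.

Define the far part by
$$\mathrm{Far}(i,j)=\sum_{p\,:\,j\notin B(C_p)}M_pr_p(y_j).$$
Let $q=q_{ij}$. Only levels $p<q$ occur in this sum, because $j\in C_p\subseteq B(C_p)$ for $p\ge q$. By (7), each remaining term of $g_{i,q}(y_j)$, at level $p$, has norm $O(c_q)\sqrt{a(j,p)}$. Substituting into (10), and using (11) for both $i$ and $j$, gives
$$\|E_{ij}\|\le\|\mathrm{Far}(i,j)\|+\|\mathrm{Far}(j,i)\|+O\big(\sqrt{\mu(i,q)\mu(j,q)}\big).$$
By Lemma 6.3, the last term contributes $\lesssim\mathcal E(\mu)$ to the sum in the lemma.

*Step 3: the far part.* By Lemma 5.2, it remains to prove that for each $i$,
$$\sum_{j\ne i}\frac{\|\mathrm{Far}(i,j)\|^2}{d_{ij}^2}\lesssim\sum_\ell\mu(i,\ell)\,\tau_{i,\ell}. \tag{12}$$

Split $\mathrm{Far}(i,j)$ according to the value of $t(C_p)$. There are at most $L+1$ values, so it suffices to treat one value $t$. Let $f_p=M_pr_p$ if $p<J$ and $t(C_p)=t$, and let $f_p=0$ otherwise. Put $G_p=\sum_{p'\le p}f_{p'}$, with $G_{-1}=0$.

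Let $w_p$ be the weights of the $(t,p)$-ball containing $i$, and put $w_{J+1}=0$. These weights decrease with $p$. Whenever $f_p\ne0$, the flat $A_{C_p}$ is a PCA flat for $w_p$.

Suppose this part of $\mathrm{Far}(i,j)$ has a term at some level $p'$. Then $u_t(i,j)=h_p$ for some $p>p'$, and the part equals $G_{p-1}(y_j)$. The representative $i'$ of $C_{p'}$ has home $t$, so
$$h_p=u_t(i',j)\le d_{i'j}\le d_{ij}+h_{p'}.$$
Hence $d_{ij}\ge h_p/2$. Also, $w_p(j)=h_p^{-2}$ and $w_p(j)-w_{p+1}(j)\ge\frac34h_p^{-2}$.

Since $G_{p-1}=G_p-f_p$, the contribution of $t$ to (12) is at most a constant times
$$\sum_p\sum_j\Big[\big(w_p(j)-w_{p+1}(j)\big)\|G_p(y_j)\|^2+w_p(j)\|f_p(y_j)\|^2\Big].$$
Now sum by parts, using $\|G_p\|^2-\|G_{p-1}\|^2+\|f_p\|^2=2\langle f_p,G_p\rangle$. The expression becomes
$$2\sum_p\sum_jw_p(j)\langle f_p(y_j),G_p(y_j)\rangle .$$
By Fact 3.1, (3) and (11), this is at most
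$$2\sum_{p<J}\tau(w_p)\Big(\sum_{p'\le p}\|M_{p'}\|\Big)^2\lesssim\sum_{p<J}\tau_{i,p}\,\mu(i,p+1).$$
Since $\tau_{i,p}\le4\tau_{i,p+1}$, this proves (12). ∎

### 6.3 Putting the Pieces Together

*Proof of Theorem 6.1.* If $T=0$, let $\beta$ be the inner product and set $H_{ij}=E_{ij}$.

If $T\ge1$, let $\beta(u,v)=\frac12(uv^\top+vu^\top)$, with the Frobenius norm. Draw independent standard Gaussian vectors $\gamma_1,\dots,\gamma_T\in\mathbb R^n$, and set
$$H_{ij}=\mathrm{tr}\,E_{ij}-\frac1T\sum_{a=1}^T\gamma_a^\top E_{ij}\gamma_a .$$
Then $\mathbb E H_{ij}^2=2\|E_{ij}\|^2/T$. In both cases, define
$$\delta'_{ij}=d_{ij}^2-H_{ii}-H_{jj}+2H_{ij}. \tag{13}$$
This matrix is symmetric with zero diagonal. Lemma 6.4 gives $\mathbb E\|\delta'-d^2\|_*^2\lesssim k\sigma^2/(T+1)$.

Consider the vectors $v\perp\mathbf 1$ with $\sum_jv_j\hat x_j=0$ and $\langle\gamma_a,y_v\rangle=0$ for all $a\le T$. The points $\hat x_j$ lie in one flat, so these vectors form a subspace of $\mathbf 1^\perp$ of codimension at most $k+T$. By (9), they satisfy $v^\top Hv=\|y_v\|^2$. Hence
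$$v^\top\delta'v=-2\|y_v\|^2+2v^\top Hv=0 .$$
Lemma 3.3 now gives both the dimension bound and the stress bound.

The algorithm computes $O(nL(J+1))$ flats and at most $nJ$ folds, and solves one convex program. The constructions in Lemmas 5.1 and 6.3 are deterministic and take polynomial time. ∎

*Proofs of Theorems 1.2 and 1.3 and Corollary 1.4.* Write $\mathrm{OPT}=\mathrm{OPT}_k(D)$. By Remark 3.4, we may assume $\mathrm{OPT}\ge2^{-\mathrm{poly}(n,b)}$.

The function $(D_{ij}-\sqrt{\delta_{ij}})^2$ is convex in $\delta_{ij}$. So we can minimize the stress over configurations in $\mathbb R^n$ by semidefinite programming, as observed in [BFN19]. If the allowed output dimension is at least $n-1$, we return this solution.

Otherwise, perturb it by an exponentially small amount to obtain distinct points $y_i$ with $J$ polynomially bounded. Before rescaling, and up to errors negligible relative to $\mathrm{OPT}$, their distances satisfy $\|D-d\|_2\le\sqrt{\mathrm{OPT}}$. The triangle inequality then gives $\sigma\le2\sqrt{\mathrm{OPT}}$. The output of Algorithm 6.2 therefore satisfies
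$$\sqrt{\mathrm{stress}_D(x)}\le\|D-d\|_2+\sqrt{\mathrm{stress}_d(x)},\qquad\mathbb E\,\mathrm{stress}_d(x)\lesssim\frac{k\cdot\mathrm{OPT}}{T+1}.$$

Taking $T=0$ proves Theorem 1.2. If $D$ is Euclidean, then $\|D-d\|_2$ is negligible, which proves Theorem 1.3.

For Corollary 1.4, take $T=\lceil kL^{O(1)}/\varepsilon^2\rceil$ with a large enough exponent. By Markov's inequality, $\mathrm{stress}_d(x)\le(\varepsilon/5)^2\,\mathrm{OPT}$ with probability at least $0.99$. In that event, $\mathrm{stress}_D(x)\le(1+\varepsilon)\mathrm{OPT}$. ∎

## References

- [ABH25] P. Anderson, A. Bakshi, S. B. Hopkins. Additive approximation schemes for low-dimensional embeddings. arXiv:2509.09652.
- [ABH26] P. Anderson, A. Bakshi, S. B. Hopkins. Entrywise low-rank approximation and matrix $p\to q$ norms via global correlation rounding. arXiv:2604.22699.
- [ACM12] W. K. Allard, G. Chen, M. Maggioni. Multi-scale geometric methods for data sets II: Geometric multi-resolution analysis. *Appl. Comput. Harmon. Anal.*, 2012.
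- [BCHJL25] A. Bakshi, V. Cohen-Addad, S. B. Hopkins, R. Jayaram, S. Lattanzi. Metric embeddings beyond bi-Lipschitz distortion via Sherali-Adams. arXiv:2311.17840.
- [BDMN26] S. Bhore, D. Dey, A. de Mesmay, A. Newman. Fitting Euclidean distances with minimum disagreements. arXiv:2612.07493.
- [BFL22] Y. Bartal, O. N. Fandina, K. G. Larsen. Optimality of the Johnson-Lindenstrauss dimensionality reduction for practical measures. arXiv:2107.06626.
- [BFN19] Y. Bartal, N. Fandina, O. Neiman. Dimensionality reduction: theoretical perspective on practical measures. NeurIPS, 2019.
- [BLMN05] Y. Bartal, N. Linial, M. Mendel, A. Naor. On metric Ramsey-type phenomena. *Ann. of Math.*, 2005.
- [CD06] L. Cayton, S. Dasgupta. Robust Euclidean embedding. ICML, 2006.
- [Dha04] K. Dhamdhere. Approximating additive distortion of embeddings into line metrics. APPROX, 2004.
- [DHKLU21] E. Demaine, A. Hesterberg, F. Koehler, J. Lynch, J. Urschel. Multidimensional scaling: approximation and complexity. arXiv:2109.11505.
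- [DK70] C. Davis, W. M. Kahan. The rotation of eigenvectors by a perturbation. III. *SIAM J. Numer. Anal.*, 1970.
- [Fan26] C. Fan. The approximation complexity of Euclidean metric repair. arXiv:2611.40693.
- [GR09] Y. Goldberg, Y. Ritov. Local Procrustes for manifold embedding: a measure of embedding quality and embedding algorithms. arXiv:0806.2669.
- [Jon90] P. W. Jones. Rectifiable sets and the traveling salesman problem. *Invent. Math.*, 1990.
- [Kru64] J. B. Kruskal. Multidimensional scaling by optimizing goodness of fit to a nonmetric hypothesis. *Psychometrika*, 1964.
- [LR99] T. Leighton, S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. *J. ACM*, 1999.
- [MN07] M. Mendel, A. Naor. Ramsey partitions and proximity data structures. *J. Eur. Math. Soc.*, 2007.
- [YZ26] L. Yan, H. Zhao. One extra dimension suffices for the complete-graph squared-stress. arXiv:2610.06531.
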